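\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[1]{\medskip\noindent(#1)\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{Piecewise affine closed forms\\ and the triangulation of symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed symplectic manifold has a triangulation in which the symplectic form is a Whitney form and every vertex star has a simplicial Darboux chart. The triangulation is bi-Lipschitz, and smooth on each open simplex. The construction gives a canonical piecewise linear symplectic structure. Lagrangian immersions and symplectomorphisms are approximated to optimal order, together with their first derivatives, by piecewise affine ones that satisfy the nonlinear constraint exactly. All results hold in arbitrary dimension. They rest on an extension theorem for continuous piecewise affine exact $1$-forms, whose constants depend on the number of pieces but not on their shapes.
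\end{abstract}

\section*{Introduction}

We study discrete fields that are continuous and piecewise affine, and that satisfy a differential constraint exactly. For the linear constraint $\rd u=0$ on a flat domain, such fields generate the three dimensional Stokes complex of Christiansen and Hu \cite{CH}. Their theory is driven by an extension property: admissible data on the boundary of a cell can be continued to the cell. They verify it for this complex on meshes with an aligned Worsey--Piper split, and they close by proposing to carry their methods over to manifolds. We take up manifolds for closed $1$-forms in any dimension. This leads to a nonlinear problem, and to a triangulation theorem.

The difficulty is that a change of coordinates which is both differentiable and piecewise affine is affine. Without an affine atlas, continuous piecewise affine forms have no meaning independent of charts. The same obstruction is known for splines on manifolds \cite{GHQ}. Graphs behave better. The graph of a closed piecewise affine $1$-form is a Lagrangian polyhedron in the cotangent bundle, and Lagrangian polyhedra are preserved by all piecewise affine symplectic maps. So one wants an atlas of the cotangent bundle with such transition maps. More generally, one may ask whether a symplectic manifold can be triangulated so that its symplectic form is represented exactly. Without the form, this is the theorem of Cairns and Whitehead \cite{Cai,Whi}. With it, one must preserve the constraint $f^\star\omega=\omega$, which interpolation destroys. In dimension two the constraint is $\det Df=1$, the finite strain version of the Stokes constraint.

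The closest earlier results known to us are the following.

-- Bertelson and Distexhe \cite{BD} show that a symplectic form can be uniformly approximated by piecewise constant Whitney forms, and that its volume form can be triangulated exactly. They leave open whether the symplectic form itself can be triangulated.

-- Gratza \cite{Gra} approximates Hamiltonian maps of flat space uniformly by piecewise linear symplectic maps.

-- Jauberteau, Rollin and Tapie \cite{JRT} approximate isotropic $2$-tori in Euclidean space uniformly by polyhedral ones. Rollin \cite{Rol} obtains convergence of first derivatives for these tori.

On the finite element side, potentials of closed piecewise affine $1$-forms are $C^1$ piecewise quadratics. Such elements were built in the plane by Powell and Sabin \cite{PS}, on arbitrary tetrahedral meshes in \cite{SSW}, and in higher dimension under alignment conditions in \cite{SW}. Wells \cite{Wel} interpolates $1$-jets on finite sets by such functions. Smooth elements and complexes on Alfeld splits have been developed much further \cite{FGN,BLP,LSW}, but their potentials have higher degree. Here degree two is essential, because piecewise affine maps can be composed and inverted.

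\bigskip

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2m$, and let $h>0$ be a small length. We prove:
\begin{itemize}
\item $M$ has an atlas of symplectic bi-Lipschitz charts with piecewise affine transition maps (Theorem \ref{th:atlas}).
\item $M$ has a triangulation with $O(h^{-2m})$ simplices, on each of which $\omega$ has constant coefficients. Every vertex star embeds in $\R^{2m}$ by a symplectic map that is affine on its simplices (Theorem \ref{th:tri}).
\item Every Lagrangian immersion of a closed manifold, in $M$ or in $\R^{2m}$, is approximated by a polyhedral Lagrangian immersion with $O(h^{-m})$ pieces. The error is $O(h^2)$ for values and $O(h)$ for derivatives (Theorem \ref{th:lag}).
\item Every symplectomorphism is approximated to the same orders by piecewise affine symplectic homeomorphisms. The piecewise linear symplectic manifold that we attach to $M$ is independent of all choices (Theorem \ref{th:maps} and Corollary \ref{cor:unique}).
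\end{itemize}
Our triangulations are bi-Lipschitz, and smooth on each \emph{open} simplex. We do not obtain smoothness up to the boundary of the simplices, which belongs to Whitehead's notion of a smooth triangulation. With that additional requirement, the question of \cite{BD} is not settled here.

Charts are modified one at a time, as in \cite{Whi}, and Poincar\'e's generating function \cite{Wei} turns each modification into a linear extension problem. Repeated compositions create arbitrarily thin pieces, so estimates that require shape regularity cannot be used. The main tool is therefore an extension theorem whose constants depend on the pieces only through their number. Its proof uses the projective invariance of splines, familiar from \cite{ASW}, and a reflection in the spirit of Hestenes \cite{Hes}.

In \S\ref{sec:ext} we prove the extension theorem, and in \S\ref{sec:gen} we transfer it to Lagrangian graphs and symplectic maps. The atlas is constructed in \S\ref{sec:atlas} and the triangulation in \S\ref{sec:tri}. Approximation and uniqueness are treated in \S\ref{sec:app}. Some remaining questions are listed at the end.

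\section{Extension of piecewise quadratic functions}\label{sec:ext}

\paragraph{Piecewise polynomials and their complexity.}
Let $U\subset\R^n$ be open. We write $\|\cdot\|_k$ for the $W^{k,\infty}$ norm on the domain of a function, and $B_R$ for the ball of radius $R$ about $0$. The open set $U_\delta$ consists of the points whose closed $\delta$-ball lies in $U$. Thus $(U_\delta)_\eta=U_{\delta+\eta}$.

\begin{definition}
A continuous map on $U$ is \emph{piecewise affine} if there is a finite list of affine maps such that, at each point, it agrees with one of them. The space $\cQ(U)$ consists of the $C^1$ functions with the same property for a finite list of polynomials of degree at most two. In both cases the length of the shortest list is called the \emph{complexity}.
\end{definition}

In this section and the next, a quantity is \emph{controlled} if it is bounded in terms of the dimension and of the parameters $R,\delta,N$ in the statement. The letter $C$ denotes controlled constants. We use the following elementary facts.
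\begin{itemize}
\item[(a)] Two distinct affine maps coincide at most on a hyperplane. So a piecewise affine map of complexity $N$ is locally affine off at most $N^2$ hyperplanes. By continuity, each member of a shortest list occurs on an open set. The complexity of a sum, composition, maximum, minimum or bi-Lipschitz inverse is bounded in terms of the complexities of the data.
\item[(b)] If $S\in\cQ(U)$, then $\nabla S$ is piecewise affine, with no larger complexity. Conversely, let $U\subset B_R$ and let $\nabla S$ be piecewise affine of complexity at most $N$. Then $S\in\cQ(U_\delta)$, with controlled complexity. Indeed, cover $U_\delta$ by a controlled number of balls in $U$, and cut them by the hyperplanes of (a).
\item[(c)] If the graph of a continuous map on $U$ lies in $N$ affine subspaces of dimension $n$, the map is piecewise affine of complexity at most $N$. Indeed, the subspaces that are not graphs project into hyperplanes, and can be discarded by continuity.
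\end{itemize}

\paragraph{Prescribing a normal derivative.}

\begin{lemma}\label{lem:normal}
Let $U\subset B_R$ be open, let $g$ be a piecewise affine function on $U$ of complexity at most $N$, and let $\delta>0$. Let $t$ be an affine function with $|\nabla t|=1$. There is a $C^1$ function $Z$ on $U_\delta\cap\{t\ge0\}$, piecewise quadratic of controlled complexity, such that:
\begin{itemize}
\item $Z=0$ and $\nabla Z=g\,\nabla t$ where $t=0$;
\item $Z=0$ where $t\ge\delta/2$, and at points farther than $\delta$ from the support of $g$;
\item $\|Z\|_2\le C\|g\|_1$.
\end{itemize}
\end{lemma}

\begin{proof}
\step{i} Put $\eta=\delta/6$, $\mu=\|g\|_0\max(0,1-t/\eta)$ and
\[
G=\max(-\mu,\min(g,\mu)).
\]
Then $G$ is piecewise affine of controlled complexity, and $\|G\|_1\le C\|g\|_1$. It equals $g$ where $t=0$, and vanishes where $t\ge\eta$ or $g=0$.

\step{ii} The function $G$ is locally affine off a controlled number of hyperplanes, with unit normals $\nu_k$. We choose a vector $e$ with
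\[
e\cdot\nabla t=1,\qquad |e-\nabla t|\le1,\qquad |e\cdot\nu_k|\ge c\quad\text{for all }k,
\]
where $1/c$ is controlled. To see that this is possible, note that the first two conditions define a disc. If the component of $\nu_k$ parallel to the disc has length at least $1/4$, the third condition excludes a strip of width at most $8c$. Otherwise $|e\cdot\nu_k|>1/2$ on the whole disc. For small $c$ the strips do not cover it.

\step{iii} Write points as $y+te$, with $y$ on the hyperplane $\{t=0\}$. For those $y$ with $y+[0,\eta]e\subset U$, put
\[
I(y,t)=\int_0^tG(y+se)\,\rd s,\qquad 0\le t\le\eta .
\]
Each line $y+\R e$ meets the $k$-th hyperplane at one parameter $s_k(y)$, an affine function of $y$ with controlled gradient. Away from these parameters $\nabla G$ is locally constant. Hence we may differentiate under the integral, and $I$ is $C^1$ by dominated convergence.

The numbers $s_k(y)$ cut $[0,t]$ into intervals, and on each of them $G$ is given by one member of its list. So $I$ is a sum of integrals of affine functions between affine limits. It is therefore piecewise quadratic, with controlled complexity. Its gradient in $y$ is a sum of values of $\nabla G$ multiplied by the lengths of these intervals, and $\partial_tI=G$. This gives $\|I\|_2\le C\|g\|_1$.

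\step{iv} Define
\[
Z(y+te)=\begin{cases}
I(y,t), & 0\le t\le\eta,\\
\tfrac12\big(I(y,\eta)+I(y,2\eta-t)\big), & \eta\le t\le2\eta,\\
\tfrac12\big(I(y,\eta)-I(y,t-2\eta)\big), & 2\eta\le t\le3\eta,\\
0,& t\ge3\eta .
\end{cases}
\]
Only values of $G$ within distance $\delta$ of $y+te$ are used, so $Z$ is defined on $U_\delta\cap\{t\ge0\}$ and has the stated support. The values match at $t=\eta,2\eta,3\eta$. The derivatives in $t$ match as well: they are $0$, $-g(y)/2$ and $0$ respectively. So $Z$ is $C^1$. At $t=0$ we have $Z=0$ and $e\cdot\nabla Z=g$, whence $\nabla Z=g\nabla t$.
\end{proof}

\paragraph{A decomposition that does not raise the degree.}
Multiplication by a partition of unity raises the degree. We use projective changes of variable instead.

\begin{lemma}\label{lem:proj}
Let $\ell_0,\dots,\ell_n$ be a basis of the affine functions on $\R^n$. Let $U\subset B_R$ be open, let $S\in\cQ(U)$ have complexity at most $N$, and let $\delta>0$. On $U_\delta$ we can write
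\[
S=D_0+\dots+D_n,\qquad D_k\in\cQ(U_\delta),
\]
where $D_k$ vanishes on $\{\ell_k=0\}$ and at points farther than $\delta$ from the support of $S$. Moreover $D_k$ has complexity at most $N^2$, and $\|D_k\|_2\le C\|S\|_2$. Here $C$ also depends on the basis, and is uniform for bases in a compact set.
\end{lemma}

\begin{proof}
There are $b_j\in\R$ and $c_j\in\R^n$ with $\sum_j b_j\ell_j(x)=1$ and $\sum_jc_j\ell_j(x)=x$. For $0\le k\le n+1$ and $\varepsilon>0$ put
\[
w_k=1+\varepsilon\sum_{j<k}b_j\ell_j,\qquad v_k=x+\varepsilon\sum_{j<k}c_j\ell_j,\qquad S_k=w_k^2\,S(v_k/w_k).
\]
Fix $\varepsilon$ so small that $w_k\ge1/2$ and $|v_k/w_k-x|<\delta$ on $B_R$. If $\pi$ is a polynomial of degree at most two, so is $w_k^2\,\pi(v_k/w_k)$. Hence $S_k\in\cQ(U_\delta)$, with complexity at most $N$ and $\|S_k\|_2\le C\|S\|_2$. By construction
\[
S_0=S,\qquad S_{n+1}=(1+\varepsilon)^2S,\qquad S_{k+1}=S_k\ \text{ on }\{\ell_k=0\}.
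\]
Take $D_k=(S_{k+1}-S_k)/((1+\varepsilon)^2-1)$.
\end{proof}

\begin{proposition}\label{prop:slab}
Let $U,S,\delta$ be as in Lemma \ref{lem:proj}, let $x_i$ be a coordinate and let $a\in\R$. There is $S'\in\cQ(U_\delta)$, of controlled complexity and with $\|S'\|_2\le C\|S\|_2$, such that
\[
S'=0\ \text{ where }x_i\le a,\qquad S'=S\ \text{ where }x_i\ge a+\delta .
\]
It vanishes at points farther than $\delta$ from the support of $S$.
\end{proposition}

\begin{proof}
We may suppose $i=1$ and $|a|\le R+\delta$. Consider the basis
\[
\ell_0=x_1-a-\delta/2,\qquad \ell_1=\ell_0+\kappa,\qquad \ell_j=\ell_0+\kappa x_j\quad(2\le j\le n),
\]
and put $t_k=\ell_k/|\nabla\ell_k|$. Fix $\kappa>0$, depending on $R$ and $\delta$, so that $|t_k-\ell_0|\le\delta/4$ on $B_R$. Then $t_k<0$ where $x_1\le a$, and $t_k\ge\delta/4$ where $x_1\ge a+\delta$.

Write $S=\sum_kD_k$ on $U_{\delta/2}$ by Lemma \ref{lem:proj}. Apply Lemma \ref{lem:normal} on $U_{\delta/2}$, with parameter $\delta/2$, to $t=t_k$ and $g=\nabla t_k\cdot\nabla D_k$. Call the result $Z_k$. On $\{t_k=0\}$ both $D_k-Z_k$ and its gradient vanish. So the function equal to $D_k-Z_k$ for $t_k\ge0$, and to $0$ for $t_k\le0$, belongs to $\cQ(U_\delta)$. Let $S'$ be the sum of these functions.
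\end{proof}

\paragraph{The extension theorem.}

\begin{theorem}\label{th:ext}
Let $U\subset B_R$ be open, let $S\in\cQ(U)$ have complexity at most $N$, and let $\delta>0$. There is $\tilde S\in\cQ(\R^n)$, with compact support in $U$, such that
\[
\tilde S=S\ \text{ on }U_\delta,\qquad \|\tilde S\|_2\le C\|S\|_2 .
\]
The constant $C$ and the complexity of $\tilde S$ are bounded in terms of $n,R,\delta,N$ only.
\end{theorem}

\begin{proof}
Define $\eta$ by $\sqrt n\,(2n+2)\eta=\delta/4$. Apply Proposition \ref{prop:slab} with parameter $\eta$, coordinate $x_1$ and $a=k\eta$, for $k\in\mathbb Z$. Consecutive differences of the results decompose $S$ on $U_\eta$ into a controlled number of terms, each supported in a slab of width $2\eta$. Decompose each term in the same way in the direction $x_2$, and so on. Each round enlarges the supports by at most $\eta$.

After $n$ rounds we have $S=\sum_\alpha S_\alpha$ on $U_{n\eta}$. The number of terms and their complexities are controlled, $\|S_\alpha\|_2\le C\|S\|_2$, and each support has diameter at most $\delta/4$. A support that meets $U_\delta$ is a compact subset of $U_{n\eta}$, so the corresponding term extends by zero. Let $\tilde S$ be the sum of these terms.
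\end{proof}

\begin{remark}
This plays the role of the extension property of \cite{CH}, for the forms $\rd S$. The mesh is not fixed, but the number of its pieces stays bounded. The potential must be part of the data, since a closed form with nonzero periods has no closed extension to $\R^n$.
\end{remark}

\section{Generating functions}\label{sec:gen}

Pullbacks by Lipschitz maps are defined almost everywhere. They commute with the exterior derivative in the sense of distributions.

\paragraph{Lagrangian graphs.}

\begin{lemma}\label{lem:graph}
Let $U\subset B_R\subset\R^n$ be open and let $\delta>0$. Let $Q,P:U\to\R^n$ and $s:U\to\R$ be locally Lipschitz, with
\[
\rd s=P\cdot\rd Q,\qquad \|Q-\id\|_1+\|P\|_1+\|s\|_0\le\varepsilon .
\]
If $\varepsilon$ is small enough, depending on $n,R,\delta$, there are a bi-Lipschitz homeomorphism $\tilde Q$ of $\R^n$ and a compactly supported $S\in W^{2,\infty}(\R^n)$ such that $\|\tilde Q-\id\|_1+\|S\|_2\le C\varepsilon$ and
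\[
\tilde Q=Q,\qquad S\circ Q=s,\qquad (\nabla S)\circ Q=P\qquad\text{on }U_\delta .
\]
If $(Q,P)$ takes its values in $N$ affine subspaces of dimension $n$, one can choose $S\in\cQ(\R^n)$, with controlled complexity. The constant $C$ then depends on $N$ too.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff with support in $U$ and controlled gradient, equal to $1$ on $U_{\delta/5}$. Put $\tilde Q=\id+\chi\,(Q-\id)$. For small $\varepsilon$, the perturbation has Lipschitz constant at most $1/2$ and size less than $\delta/5$. So $\tilde Q$ is a bi-Lipschitz homeomorphism, and its inverse maps $V=U_{2\delta/5}$ into $U_{\delta/5}$.

On $V$ the function $S_0=s\circ\tilde Q^{-1}$ has gradient $P\circ\tilde Q^{-1}$, so $\|S_0\|_2\le C\varepsilon$. Since $Q(U_\delta)\subset V_{2\delta/5}$, it suffices to extend $S_0$ from $V_{2\delta/5}$. In general we multiply by a smooth cutoff. Under the last hypothesis, facts (c) and (b) show that $S_0\in\cQ(V_{\delta/5})$ with controlled complexity, and we use Theorem \ref{th:ext}.
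\end{proof}

\paragraph{Symplectic maps.}
On $\R^{2m}$ let $\omega_0=\sum\rd p_i\wedge\rd q_i$. Define $J$ by $\omega_0(u,v)=Ju\cdot v$, and put $\lambda=\frac12\omega_0(x,\rd x)$, so that $\rd\lambda=\omega_0$. An \emph{action} of a map $f$ relative to a map $g$ is a locally Lipschitz function $a$ with
\[
\rd a=f^\star\lambda-g^\star\lambda .
\]
If $g$ is not mentioned, it is the identity. A map that has an action is symplectic.

For a map $f$, put $\mu=(\id+f)/2$ and $v=f-\id$. Substituting $f=\mu+v/2$ and $\id=\mu-v/2$ gives
\begin{equation}\label{eq:mid}
f^\star\lambda-\lambda=Jv\cdot\rd\mu+\tfrac12\,\rd\big(\omega_0(\mu,v)\big).
\end{equation}
Conversely, let $S\in W^{2,\infty}(\R^{2m})$ have small norm, and put $Y=J^{-1}\nabla S$. Then
\begin{equation}\label{eq:gS}
g_S=(\id+\tfrac12Y)\circ(\id-\tfrac12Y)^{-1}
\end{equation}
is a bi-Lipschitz homeomorphism with $\|g_S-\id\|_1\le C\|S\|_2$. For this map $\mu=(\id-\frac12Y)^{-1}$ and $v=Y\circ\mu$. By \eqref{eq:mid} it has the action
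\begin{equation}\label{eq:aS}
a_S=S\circ\mu+\tfrac12\omega_0(\mu,v).
\end{equation}
If $S\in\cQ(\R^{2m})$, then $g_S$ is piecewise affine, with complexity bounded in terms of that of $S$.

\begin{proposition}\label{prop:symp}
Let $U\subset B_R\subset\R^{2m}$ be open and let $\delta>0$. Let $f:U\to\R^{2m}$ have an action $a$, with $\|f-\id\|_1+\|a\|_0\le\varepsilon$.
\begin{itemize}
\item If $\varepsilon$ is small enough, there is a compactly supported $S$ with $\|S\|_2\le C\varepsilon$ such that $g_S=f$ and $a_S=a$ on $U_\delta$.
\item If $f$ is piecewise affine of complexity at most $N$, one can take $S\in\cQ(\R^{2m})$ with controlled complexity. In this case $C$ and the smallness condition depend on $N$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq:mid}, Lemma \ref{lem:graph} applies to $Q=\mu$, $P=Jv$ and $s=a-\frac12\omega_0(\mu,v)$. The image of $(Q,P)$ is a linear image of the graph of $f$. So in the second case it lies in $N$ affine subspaces of dimension $2m$. For $x\in U_\delta$ the resulting $S$ gives $Y(\mu(x))=v(x)$. Hence $\id-\frac12Y$ maps $\mu(x)$ to $x$, and $\id+\frac12Y$ maps it to $f(x)$. Formulas \eqref{eq:gS} and \eqref{eq:aS} give the claim.
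\end{proof}

\begin{lemma}\label{lem:smooth}
Let $S\in W^{2,\infty}(\R^{2m})$ have small norm and let $O$ be open. There is $S'$ such that $g_{S'}$ is smooth on $O$ and equals $g_S$ outside $O$. Moreover $\|S'\|_2\le C\|S\|_2$, with $C$ depending only on $m$.
\end{lemma}

\begin{proof}
Put $O'=(\id-\frac12Y)^{-1}(O)$. Let $(\chi_k)_{k\ge1}$ be a locally finite smooth partition of unity on $O'$, with compact supports. Choose mollifications $S_k$ of $S$ with $\|\chi_k\|_2\|S_k-S\|_1\le2^{-k}\|S\|_2$, and put
\[
S'=S+\sum_k\chi_k\,(S_k-S).
\]
The series converges in $C^1$. Since $\sum\chi_k\le1$ and $\|S_k\|_2\le\|S\|_2$, its partial sums are bounded by $C\|S\|_2$ in $W^{2,\infty}$. The function $S'$ is smooth on $O'$, and $\nabla S'=\nabla S$ outside $O'$. Thus the homeomorphisms $\id\pm\frac12Y$ are unchanged outside $O'$, and they become smooth diffeomorphisms on $O'$. The claim follows from \eqref{eq:gS}.
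\end{proof}

\section{Piecewise affine Darboux atlases}\label{sec:atlas}

\paragraph{Regular families.}
Let $(M,\omega)$ be a symplectic manifold of dimension $2m$, with an auxiliary Riemannian metric, and let $X\subset M$ be compact.

\begin{definition}
A \emph{piecewise affine Darboux atlas} over $X$ is a set of bi-Lipschitz embeddings $\psi$ of open subsets of $M$ into $\R^{2m}$, whose domains cover $X$, such that $\psi^\star\omega_0=\omega$ and all transition maps are piecewise affine.

A family $(\cA_h)$ of such atlases, indexed by small $h>0$, is \emph{regular} if there are constants $c,C>0$ and a fixed finite set of smooth Darboux charts, each extending past the compact closure of its domain, such that:
\begin{itemize}
\item every ball of radius $ch$ centered in $X$ lies in the domain of a chart of $\cA_h$;
\item for every $\psi\in\cA_h$, one of the fixed charts $\varphi$ is defined on the domain of $\psi$, with $|\psi-\varphi|\le Ch^2$ and $|D\psi-D\varphi|\le Ch$;
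\item all transition maps have complexity at most $C$.
\end{itemize}
\end{definition}

The notion does not depend on the metric, and it is preserved by products. On $\R^{2m}$ and on flat symplectic tori the standard charts give a regular family.

\paragraph{Scaling.}
In the proofs we measure lengths in units of $h$. That is, we divide the metric and $\omega$ by $h^2$, and we divide charts by $h$ after a translation. The second condition above becomes $\|\psi-\varphi\|_1=O(h)$. Transition maps between the smooth charts have bounded first derivatives, and second derivatives of size $O(h)$.

From now on, ``bounded'' and $O(\cdot)$ are uniform in $h$ and in the position. Each construction has a bounded number of stages, and constants may grow at each stage. The complexity produced by a stage does not depend on $h$. So all smallness conditions of \S\ref{sec:gen} hold once $h$ is small enough.

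For maps into a bounded part of $\R^{2m}$, write $f\approx g$ if $\|f-g\|_1=O(h)$ and $f$ has an action of size $O(h)$ relative to $g$. Actions add, so this relation is transitive. It is preserved by composition on the right with uniformly bi-Lipschitz maps. It is also preserved by composition on the left with bounded affine symplectic maps $A$, because $A^\star\lambda-\lambda$ is the differential of a linear function.

\paragraph{Existence.}

\begin{theorem}\label{th:atlas}
Over every compact subset $X$ of a symplectic manifold there is a regular family of piecewise affine Darboux atlases.
\end{theorem}

\begin{proof}
\step{i} Fix any $R\ge3$, and work in scaled units. Let $(x_i)$ be a maximal set of points of $X$ at mutual distances at least $1$. Write $B_i(\rho)$ for the ball of radius $\rho$ about $x_i$. The balls $B_i(1)$ cover $X$. Color the points with a bounded number $K$ of colors, so that points of the same color are more than $10R$ apart. Call $j$ a neighbor of $i$ if $B_j(R+1)$ meets $B_i(R+1)$. Let $K'$ bound the number of neighbors, and put $\eta=1/(K(K'+1))$.

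Fix a finite smooth Darboux atlas near $X$. For each $i$ choose one of its charts that contains $B_i(10R)$, center it at $x_i$, scale it, and call it $\varphi_i$. For a neighbor $j$ of $i$, let $A_{ij}$ be the first order Taylor polynomial of $\varphi_i\circ\varphi_j^{-1}$ at $\varphi_j(x_i)$. It is affine and symplectic, and bounded with bounded inverse. We have
\begin{equation}\label{eq:Aij}
A_{ij}\circ\varphi_j\approx\varphi_i\qquad\text{on }B_i(R+1).
\end{equation}
Indeed the difference of the two maps is $O(h)$ in $C^1$, and the action is obtained by integrating a closed $1$-form of size $O(h)$ on a ball.

\step{ii} We construct the charts one color at a time, in the form $\psi_i=g_{S_i}\circ\varphi_i$, where $S_i$ has compact support in a bounded set and $\|S_i\|_2=O(h)$. In particular $\psi_i\approx\varphi_i$ on $B_i(10R)$. The induction hypothesis is that, for the charts already constructed, $\psi_j\circ\psi_{j'}^{-1}$ is piecewise affine of bounded complexity over $B_j(\rho)\cap B_{j'}(\rho)$. The radius $\rho$ starts at $R+1$ and decreases by $(K'+1)\eta$ for each color. Points of the same color are not neighbors, so they can be treated separately.

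Let $i$ have the next color, and let $j_1,\dots,j_l$ be its neighbors of earlier colors. Put $\rho_s=\rho-s\eta$ and
\[
W_s(r)=B_i(r)\cap\big(B_{j_1}(r)\cup\dots\cup B_{j_s}(r)\big).
\]
We shall construct maps $\theta_s\approx\varphi_i$ on $W_s(\rho_s)$ such that, for $t\le s$, the map $\theta_s\circ\psi_{j_t}^{-1}$ is piecewise affine of bounded complexity over $B_i(\rho_s)\cap B_{j_t}(\rho_s)$. For $s=0$ the domain is empty.

\step{iii} Suppose that $\theta_{s-1}$ is given, with action $a$ relative to $\varphi_i$. Put $j=j_s$ and $\chi=A_{ij}\circ\psi_j$. By \eqref{eq:Aij}, $\chi\approx\varphi_i$ on $B_i(R+1)$, say with action $a'$. Consider
\[
f=\theta_{s-1}\circ\chi^{-1}\qquad\text{on}\qquad U=\chi\big(W_{s-1}(\rho_{s-1})\cap B_j(\rho_{s-1})\big).
\]
Then $f\approx\id$, with action $(a-a')\circ\chi^{-1}$. Over each $B_{j_t}(\rho_{s-1})$ with $t<s$ we have
\[
f=(\theta_{s-1}\circ\psi_{j_t}^{-1})\circ(\psi_{j_t}\circ\psi_j^{-1})\circ A_{ij}^{-1}.
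\]
So $f$ is piecewise affine of bounded complexity, by the two induction hypotheses.

Since $\chi$ is uniformly bi-Lipschitz, there is $\delta>0$, independent of $h$, such that $\chi$ maps $W_{s-1}(\rho_s)\cap B_j(\rho_s)$ into $U_\delta$. The second part of Proposition \ref{prop:symp} gives a piecewise affine $g_S\approx\id$ that agrees with $f$ on $U_\delta$, together with its action. Define
\[
\theta_s=\begin{cases}\theta_{s-1}&\text{on }W_{s-1}(\rho_s),\\ g_S\circ\chi&\text{on }B_i(\rho_s)\cap B_j(\rho_s).\end{cases}
\]
On the overlap the two expressions agree, and so do their actions $a$ and $a_S\circ\chi+a'$. Thus $\theta_s$ has the required properties.

\step{iv} Apply the first part of Proposition \ref{prop:symp} to $\theta_l\circ\varphi_i^{-1}$. It gives $S_i$ such that $\psi_i=g_{S_i}\circ\varphi_i$ agrees with $\theta_l$ on $W_l(\rho_{l+1})$. This completes the induction step.

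After the last color the radius is $R$. The charts $\psi_i$, restricted to $B_i(R)$ and scaled back, form the regular family.
\end{proof}

\section{Triangulations}\label{sec:tri}

\paragraph{A mesh adapted to the atlas.}
Now let $M$ be closed and $X=M$. We keep the notation and the scaled units of the last proof. Choose constants $b$ and $D\ge1$ such that, for small $h$, the set
\[
C_i=\psi_i^{-1}\big([-b,b]^{2m}\big)
\]
contains $B_i(1)$ in its interior, while $\psi_i^{-1}([-2b,2b]^{2m})\subset B_i(D)$. These constants depend only on the smooth charts. We may therefore take $R=10D$.

\begin{lemma}\label{lem:mesh}
There is a triangulation $\cT$ of $M$ in which each $C_i$ is a subcomplex with a bounded number of simplices, and $\psi_i$ is affine on each of these simplices.
\end{lemma}

\begin{proof}
Suppose that the union of the $C_j$ of the first few colors has such a triangulation, and let $i$ have the next color. Let $\cT'$ consist of the simplices that meet $C_i$, and their faces. There are boundedly many of them, and they lie in $B_i(R)$. Each of them is a union of boundedly many convex polytopes on which $\psi_i$ is affine, by fact (a).

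Choose a bounded number of hyperplanes in $\R^{2m}$ so that the cube $[-b,b]^{2m}$, and the images under $\psi_i$ of all these polytopes, are unions of cells of the arrangement. Subdivide those cells barycentrically and pull back by $\psi_i$. This triangulates $C_i\cup|\cT'|$, and it subdivides $\cT'$ linearly. Extend the subdivision to the other simplices that have a face in $\cT'$, by coning over their boundaries in order of increasing dimension. These simplices do not meet $C_i$, so the result is a simplicial complex.

All changes take place in $B_i(R)$, so points of one color do not interfere. The number of colors is bounded, hence so is the final number of simplices in each $C_i$.
\end{proof}

\paragraph{The triangulation theorem.}

\begin{theorem}\label{th:tri}
Let $(M,\omega)$ be a closed symplectic manifold of dimension $2m$. For every small $h>0$ there are a simplicial complex $\cT$ with $O(h^{-2m})$ simplices and a bi-Lipschitz homeomorphism $\Theta:|\cT|\to M$ such that:
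\begin{itemize}
\item $\Theta$ is a smooth embedding of each open simplex, of any dimension, onto a set of diameter $O(h)$;
\item $\Theta^\star\omega$ has constant coefficients on each open simplex, and these constant forms are compatible with pullback to faces, so that they define a closed Whitney $2$-form;
\item the closed star of each vertex has an embedding in $\R^{2m}$, affine on each simplex, that pulls $\omega_0$ back to $\Theta^\star\omega$.
\end{itemize}
\end{theorem}

\begin{proof}
\step{i} Take $\cT$ from Lemma \ref{lem:mesh}, and identify $|\cT|$ with $M$. There are $O(h^{-2m})$ points $x_i$, which gives the number of simplices. Each vertex is interior to some subcomplex $C_i$, so its closed star lies in $C_i$. Hence, for each simplex $\tau$, the union of the simplices containing $\tau$ lies in some $C_i$.

We construct $\Theta$ as a symplectic bi-Lipschitz homeomorphism of $M$. We start from the identity and modify it once for each dimension $k=0,1,\dots,2m$. Throughout, in the scaled charts $\varphi_i$, it remains within $O(h)$ of the identity in $W^{1,\infty}$.

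\step{ii} For a $k$-simplex $\tau$, let $O_\tau$ be the open star of its barycenter in the barycentric subdivision of $\cT$. This open set contains the open simplex $\tau$ and misses all other open simplices of dimension at most $k$. For fixed $k$ the sets $O_\tau$ are disjoint.

Choose $i$ for $\tau$ as in (i). On the cube $(-2b,2b)^{2m}$ the map $f=\varphi_i\circ\Theta\circ\psi_i^{-1}$ is symplectic, and $\|f-\id\|_1=O(h)$. The cube is convex, so $f$ has an action of size $O(h)$. By the first part of Proposition \ref{prop:symp}, $f=g_S$ near $[-b,b]^{2m}$, with $\|S\|_2=O(h)$. Apply Lemma \ref{lem:smooth} with $O=\psi_i(O_\tau)$, and replace $\Theta$ on $O_\tau$ by
\[
\varphi_i^{-1}\circ g_{S'}\circ\psi_i .
\]
The homeomorphisms $g_S$ and $g_{S'}$ agree outside $O$, so the image of $O_\tau$ is unchanged. Doing this for all $k$-simplices gives a new symplectic bi-Lipschitz homeomorphism. It is still within $O(h)$ of the identity, because the $O_\tau$ are disjoint and the constant in Lemma \ref{lem:smooth} does not depend on $O$.

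\step{iii} Now $\Theta\circ\psi_i^{-1}$ is a smooth symplectic embedding of $O$, and $\psi_i$ is affine on $\tau$. So $\Theta$ is a smooth embedding of the open simplex $\tau$, and $\Theta^\star\omega=\psi_i^\star\omega_0$ there. Later rounds do not change $\Theta$ on $\tau$.

The constant form $\psi_i^\star\omega_0$ on $\tau$ does not depend on the choice of $C_i\supset\tau$, since the affine pieces of the transition maps are symplectic. This gives the compatibility with faces, and the $\psi_i$ are the required embeddings of the stars.
\end{proof}

\section{Lagrangian submanifolds and symplectic maps}\label{sec:app}

\paragraph{A chain rule.}
We need to restrict identities that hold almost everywhere to sets of measure zero.

\begin{lemma}\label{lem:chain}
Let $\tau$ be a Lipschitz map from an open set $V\subset\R^n$ to a manifold with a smooth $1$-form $\beta$. Suppose that $\alpha-\tau^\star\beta=\rd b$ almost everywhere, with $\alpha$ smooth and $b$ Lipschitz. Then, for every locally Lipschitz map $F$ from an open subset of $\R^k$ into $V$,
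\[
F^\star\alpha-(\tau\circ F)^\star\beta=\rd(b\circ F)\qquad\text{almost everywhere.}
\]
\end{lemma}

\begin{proof}
The statement is local. By Fubini's theorem, for almost every small vector $z$, the map $F+z$ sends almost every point to a point where $\tau$ and $b$ are differentiable and the identity holds. So the conclusion holds for $F+z$. As $z\to0$, the maps $F+z$, $\tau\circ(F+z)$ and $b\circ(F+z)$ converge uniformly, and their derivatives converge weak-$*$. We can pass to the limit.
\end{proof}

\paragraph{Lagrangian immersions.}

\begin{theorem}\label{th:lag}
Let $(\cA_h)$ be a regular family over $X\subset M$. Let $\iota:L\to M$ be a smooth Lagrangian immersion of a closed manifold, with image in $X$. For small $h$ there is a Lipschitz map $f:L\to M$ such that:
\begin{itemize}
\item in fixed smooth charts, $|f-\iota|=O(h^2)$ and $|Df-D\iota|=O(h)$;
\item $L$ is covered by $O(h^{-m})$ open sets, each of which $f$ maps homeomorphically onto the graph of a closed piecewise affine $1$-form of bounded complexity, in a chart of $\cA_h$ followed by an affine symplectic map;
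\item for every Lipschitz loop $\gamma$ in $L$, the thin strip between $\iota\circ\gamma$ and $f\circ\gamma$ has symplectic area zero.
\end{itemize}
If $\iota$ is an embedding, so is $f$.
\end{theorem}

\begin{proof}
\step{i} Let $E$ be a tubular neighborhood of $L$ in its normal bundle, mapped to $M$ by a local diffeomorphism. We pull back $\omega$, the metric, and the charts on balls of radius $ch$, and we work in $E$. By the relative Poincar\'e lemma \cite{MS}, $\omega=\rd\beta$ on $E$, where the $1$-form $\beta$ is zero at all points of $L$. In scaled units, $|\beta|$ is bounded by a constant times the distance to $L$.

Call a pair $(f,a)$, defined on an open set $U\subset L$, \emph{good} if:
\begin{itemize}
\item $\|f-\iota\|_1=O(h)$ in the scaled smooth charts;
\item $f^\star\beta=\rd a$, with $a=O(h)$;
\item for every $x\in L$ and every chart $\psi$ defined on the ball $B(x,c)$, the set $\psi(f(U)\cap B(x,c))$ lies in a bounded number of affine Lagrangian planes.
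\end{itemize}
Transition maps have bounded complexity and symplectic pieces. So it suffices to check the last condition locally, in one chart.

\step{ii} Fix $x\in L$, a chart $\psi$ defined on $B(x,c)$, and the associated smooth chart $\varphi$. Compose both with one affine symplectic map, bounded with bounded inverse, so that $\varphi(x)=0$ and $D\varphi$ maps $T_xL$ onto $\{p=0\}$. Then $y=q\circ\varphi$ is a coordinate on $L$ near $x$, and
\[
\psi(\iota(y))=(y,0)+O(h)\qquad\text{in }W^{1,\infty}.
\]
Choose a small $\rho>0$, independent of $h$ and $x$, such that this holds for $|y|<2\rho$ and $V=\{|q|<\rho,\ |p|<\rho\}$ lies in $\psi(B(x,c))$. Then choose $r>0$, also independent of $h$ and $x$, such that $|y|<\rho/2$ on the ball $B_L(x,4r)$ of $L$.

The form $p\cdot\rd q-(\psi^{-1})^\star\beta$ is closed and bounded on $V$. Write it as $\rd b$, with $b$ Lipschitz and $b(0)=0$. On any slab $|p|=O(h)$ in $V$, both terms are $O(h)$. Hence $b=O(h)$ on such a slab.

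\step{iii} Let $(f,a)$ be good on $U$. Over $U\cap B_L(x,4r)$ write $\psi\circ f=(Q,P)$ in the coordinate $y$, and put $s=a+b(Q,P)$. By Lemma \ref{lem:chain}, $\rd s=P\cdot\rd Q$. The other hypotheses of Lemma \ref{lem:graph} hold with $\varepsilon=O(h)$, including the one on affine subspaces. We obtain $\tilde Q$ and $S\in\cQ(\R^m)$. On $B_L(x,2r)$ put
\[
F=\big(\tilde Q,(\nabla S)\circ\tilde Q\big),\qquad \tilde f=\psi^{-1}\circ F,\qquad \tilde a=S\circ\tilde Q-b\circ F .
\]
The map $F$ is within $O(h)$ of $(y,0)$ in $W^{1,\infty}$, and it parametrizes the graph of $\rd S$. Lemma \ref{lem:chain} gives $\tilde f^\star\beta=\rd\tilde a$. So $(\tilde f,\tilde a)$ is good. Given any fixed $\eta\in(0,r)$, we can choose the parameter $\delta$ of Lemma \ref{lem:graph} so that this pair agrees with $(f,a)$ at those points of $B_L(x,2r)$ whose $\eta$-ball lies in $U$.

\step{iv} Take a maximal $r$-separated set in $L$. Color it with a bounded number $K$ of colors, so that points of one color are more than $4r$ apart. Put $\eta=r/(2K)$ and $r_k=2r-k\eta$. Suppose that a good pair is defined on the union of the balls of radius $r_k$ about the points of the first $k$ colors. Shrink these balls to radius $r_{k+1}$. By (iii) the pair extends to the balls of radius $r_{k+1}$ about the points of the next color, which are disjoint. After $K$ stages we have a good pair on all of $L$.

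Scaling back gives the first two claims. The third follows from Stokes' theorem, since $f^\star\beta=\rd a$ holds along $\gamma$ by Lemma \ref{lem:chain}. Finally, a small Lipschitz perturbation of a smooth embedding of a closed manifold is an embedding.
\end{proof}

\begin{remark}
In $M=\R^{2m}$ the theorem says that every closed immersed Lagrangian submanifold is a limit of Lagrangian polyhedra, with convergence of tangent planes. The relation between the derivative error and the number of pieces cannot be improved. If the Gauss map of $\iota$ is an immersion, a flat convex piece with derivative error $O(h)$ has diameter $O(h)$, so at least a constant times $h^{-m}$ pieces are needed.
\end{remark}

\begin{remark}
Let $M$ be the cotangent bundle of a closed manifold, and let $X$ be a disc bundle in it. Theorem \ref{th:atlas} gives a meaning to continuous piecewise affine closed $1$-forms on the base: they are the forms whose graphs are polyhedral in $\cA_h$. By Theorem \ref{th:lag} they approximate every smooth closed $1$-form with values in $X$, within its cohomology class, at the orders known in flat space. On a flat torus, with the standard charts, they are the usual continuous piecewise affine closed forms. In general we do not obtain a linear space.
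\end{remark}

\paragraph{Symplectomorphisms and uniqueness.}

\begin{theorem}\label{th:maps}
Let $\Phi:M\to M'$ be a symplectomorphism of closed manifolds, equipped with regular families $(\cA_h)$ and $(\cA'_h)$. For small $h$ there is a symplectic bi-Lipschitz homeomorphism $\Phi_h:M\to M'$, piecewise affine in the charts of $\cA_h$ and $\cA'_h$, such that
\[
|\Phi_h-\Phi|=O(h^2),\qquad |D\Phi_h-D\Phi|=O(h).
\]
It has $O(h^{-2m})$ affine pieces in suitable charts.
\end{theorem}

\begin{proof}
Give $M\times M'$ the form $\omega'-\omega$ and the product atlases, after composing the charts of $M$ with $(q,p)\mapsto(q,-p)$. Apply Theorem \ref{th:lag} to the Lagrangian embedding $x\mapsto(x,\Phi(x))$. We obtain a map $(f_1,f_2)$.

On every ball of a fixed small radius, $f_1$ is a small Lipschitz perturbation of the identity. So it is injective on the ball, and its image contains the center. Since $f_1$ moves points by $O(h^2)$, it is a bi-Lipschitz homeomorphism of $M$. The same holds for $\Phi^{-1}\circ f_2$. Put $\Phi_h=f_2\circ f_1^{-1}$. The estimates follow from those for $f_1$ and $f_2$. In each of $O(h^{-2m})$ patches, the graph of $\Phi_h$ lies in boundedly many Lagrangian planes. By fact (c), $\Phi_h$ is piecewise affine there, and its pieces are symplectic.
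\end{proof}

\begin{corollary}\label{cor:unique}
Let $M$ be closed. Up to piecewise affine symplectic homeomorphism, $(M,\cA_h)$ is independent of the regular family, and of $h$ once $h$ is small enough. It depends only on the symplectomorphism class of $M$.
\end{corollary}

\begin{proof}
Theorem \ref{th:maps} compares two families at the same small $h$. Suppose that $(M,\cA_h)$ and $(M,\cA_{h'})$ were not isomorphic for some $h'\in[h/2,h]$, for arbitrarily small $h$. Replacing $\cA_h$ by $\cA_{h'}$ for these $h$ would give another regular family, contradicting Theorem \ref{th:maps}. Any two small values of $h$ are joined by a finite chain of such steps.
\end{proof}

\section*{Outlook}

Several questions are left open.
\begin{itemize}
\item Can $\Theta$ be made smooth on the closed simplices? Our smoothing keeps first derivatives bounded near the faces, but gives no control of higher ones.
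\item The number of simplices is optimal, but their shapes are not controlled, and the mesh of an approximation depends on the map being approximated. For computation it would be valuable to know whether one fixed mesh can carry enough exactly symplectic maps when $m\ge2$.
\item Isotropic submanifolds of dimension less than $m$, which are treated for tori in \cite{JRT,Rol}, are not covered by Theorem \ref{th:lag}. They seem to call for a version of Theorem \ref{th:ext} with linear conditions along a subspace.
\item Lemma \ref{lem:proj} is projective in nature. This suggests a similar theory for contact manifolds, with piecewise projective transition maps.
\end{itemize}

\end{document}
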